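\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\F{\mathscr F}
\def\D{\mathscr D}
\def\E{\mathscr E}
\def\V{\mathscr V}
\def\X{\mathscr X}
\def\G{\mathscr G}
\def\M{\mathscr M}
\def\I{\mathscr I}
\def\Q{\mathscr Q}
\def\HH{\mathscr H}
\def\Z{\mathscr Z}
\def\Lie{\mathcal L}
\def\bL{\mathbf L}
\def\bP{\mathbf P}
\def\bR{\mathbf R}
\def\kk{\mathfrak k}
\def\p{\partial}
\def\eps{\epsilon}
\def\hat{\widehat}
\def\tilde{\widetilde}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Determination of space-time metrics]{Determination of space-time metrics without a linearization stability assumption}
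\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Einstein equations in dimension $n\ge4$, in vacuum or coupled to scalar and Maxwell fields, on an arbitrary globally hyperbolic background. We prove that small experiments in a thin laboratory around a freely falling observer determine the metric, up to isometry, in the chronological diamond of the observer. Conjugate points are allowed, and no linearization stability or non-degeneracy condition is imposed. The sources are confined to the laboratory but may be present until the measurement ends. If they must be switched off earlier, the conclusion still holds provided that the background has no causal symmetry in the last part of the laboratory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\hat g$ be a space-time metric which, together with some matter fields, solves the Einstein equations. An observer who places a small stress-energy tensor $\F$ near a world line replaces $\hat g$ by a solution of
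\[
\Ein(g)=T+\F ,
\]
where $T$ is the stress-energy tensor of the matter, and can record this solution near the same line. We ask whether such records determine $\hat g$ in the region with which the observer can exchange signals. The Bianchi identity imposes $\operatorname{div}_g(T+\F)=0$. This constraint involves the unknown solution, so it is not clear that there are enough experiments. We construct them on every background, and prove that they determine the metric up to isometry (Theorem \ref{main}). This includes the Einstein equations with no matter fields at all. Our sources may still be present when the record ends. For sources of compact support we obtain the same conclusion under an explicit condition on the symmetries of the background (Theorem \ref{mainc}).

Nonlinear wave interactions were brought into this subject by Kurylev, Lassas and Uhlmann \cite{KLU,KLU1}. With Oksanen \cite{KLOU}, they determined the conformal class for the Einstein-scalar field equations, and the metric in vacuum regions. They allow conjugate points, but need four background scalar fields with linearly independent differentials near the observer. Lassas, Uhlmann and Wang \cite{LUW1} probe vacuum backgrounds with electromagnetic sources. Uhlmann and Wang \cite{UW} obtained the isometry class under two hypotheses: absence of conjugate points, and microlocal linearization stability. They indicate that the first can be removed by the arguments of \cite{KLU1}. To our knowledge the second has been verified only in the presence of non-degenerate scalar fields, and it is false for the Minkowski vacuum (Remark \ref{mink}).

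We use several ideas from other work. Three-wave interactions and Gaussian beams were applied to inverse problems in \cite{CLOP,FO,FLO}, and we get the conformal class from the geometric theorem of Feizmohammadi, Lassas and Oksanen \cite{FLO}. Reading the conformal factor from the strength of an interaction goes back to \cite{LUW,UW}. Our interaction symbol is the classical graviton scattering amplitude \cite{DW}. We evaluate it by the polarized $U(1)$ reduction, which is also the setting of \cite{LV}. Section \ref{sec-off} draws on the theory of Taub charges \cite{Mo}, on solving conservation laws modulo Killing fields \cite{CS,Hi}, and on the removal of such obstructions by quadratic effects in gluing problems \cite{CR,MOT}.

\section{The main results}
Let $(M,\hat g)$ be a smooth, time oriented, globally hyperbolic Lorentzian manifold of dimension $n\geq4$ and signature $(-,+,\dots,+)$. Fix a Cauchy temporal function $t$ and put $M(t_0)=\{t<t_0\}$. The sets $I^\pm$, $J^\pm$ refer to $\hat g$ unless they carry a subscript, and $I(p,q)=I^+(p)\cap I^-(q)$. Norms are taken with an auxiliary Riemannian metric. We write $\Box=\nabla^b\nabla_b$, and $\xi\cdot\eta$ for the $\hat g$ product of covectors.

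A \emph{field} is a triple $u=(g,\phi,F)$ consisting of a Lorentzian metric, a function with values in $\R^L$, and a closed two-form with values in $\R^N$. Here $L,N\ge0$. For a smooth potential $\V$ on $\R^L$, the action
\begin{equation}\label{action}
\int\Big(\tfrac12\Scal(g)-\tfrac12\nabla^b\phi\,\nabla_b\phi-\tfrac14F_{bc}F^{bc}-\V(\phi)\Big)dv_g
\end{equation}
has the Euler-Lagrange expression
\begin{gather*}
E(u)=\Big(-\tfrac12(\Ein(g)-T)^{bc},\ \Box_g\phi-\p_\phi\V,\ \nabla_bF^{bc}\Big)dv_g,\\
T_{bc}=\nabla_b\phi\,\nabla_c\phi+F_{bd}F_c{}^d-\big(\tfrac12\nabla^d\phi\,\nabla_d\phi+\tfrac14F_{de}F^{de}+\V\big)g_{bc}.
\end{gather*}
We call $\F=E(u)$ the \emph{source} of $u$. Up to normalization, its components are an external stress-energy tensor, a scalar source and an electric current. When $L=N=0$, the number $\V$ is the cosmological constant. A \emph{background} is a smooth field $\hat u=(\hat g,\hat\phi,\hat F)$ with $E(\hat u)=0$ and $\hat g$ as above.

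The observer is a future pointing time-like geodesic $\mu:[-1,1]\to M$, with an orthonormal frame of $\dot\mu(-1)^\perp$. Let $-1<s_-<s_+<1$ and $p_\pm=\mu(s_\pm)$. If $g$ is close to $\hat g$ and equals it near $\mu(-1)$, the same initial data define Fermi coordinates $\Phi_g(s,y)$ for $g$. The \emph{laboratory} is
\[
V=\Phi_{\hat g}(Z),\qquad Z=(-1,1)\times\{y\in\R^{n-1}:|y|<r\},
\]
and we use $(s,y)$ as coordinates near $\overline V$. We take $t_0$ with $\overline V\subset M(t_0)$. The radius $r>0$ is any number so small that
\begin{itemize}
\item $\Phi_{\hat g}$ embeds a neighborhood of $\overline Z$, on which $\p_s$ and $ds$ are time-like;
\item the discs $\overline V\cap\{s=\mathrm{const}\}$ are acausal in $M$;
\item $\overline V\cap\{s\ge s_-\}\subset I^+(\mu(-1))$.
\end{itemize}
The second property holds for small $r$, also for all nearby metrics. Indeed, $t$ changes by $O(r)$ along a causal curve with both ends on a disc. The curve therefore stays in the chart, where $s$ is a time function.

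Fix an integer $k$. The set $\E(\delta)$ of \emph{experiments} consists of the fields $u$ on $M(t_0)$ with $\|u-\hat u\|_{C^k}<\delta$ and $\supp(u-\hat u)\subset I^+(\mu(-1))$ such that
\begin{equation}\label{confined}
\supp E(u)\cap I_g^-(\Phi_g(Z))\subset\Phi_g(Z).
\end{equation}
Thus every source that can influence the laboratory lies inside it. Let $\E_c(\delta)$ be the subset on which $\supp E(u)$ is a compact subset of $\Phi_g(Z)$. The \emph{record} of $u$ is the pair $(\Phi_g^*u,\Phi_g^*E(u))$ on $Z$. The data sets $\D(\delta)$ and $\D_c(\delta)$ are the sets of records of the elements of $\E(\delta)$ and $\E_c(\delta)$.

\begin{theorem}\label{main}
For $i=1,2$, let $\hat u^{(i)}$ be a background on $M^{(i)}$ with an observer $\mu^{(i)}$. The numbers $n,L,N,r,s_\pm$ are the same for both, while the potentials may differ. Let $k\ge k_0(n)$ and let $\delta>0$ be sufficiently small. Suppose that $\D^{(1)}(\delta)=\D^{(2)}(\delta)$, or merely that for some $\delta'>0$
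\begin{equation}\label{hyp}
\D^{(1)}(\delta')\subset\D^{(2)}(\delta),\qquad \D^{(2)}(\delta')\subset\D^{(1)}(\delta).
\end{equation}
Then $\Psi^*\hat g^{(2)}=\hat g^{(1)}$ for a diffeomorphism $\Psi:I(p_-^{(1)},p_+^{(1)})\to I(p_-^{(2)},p_+^{(2)})$.
\end{theorem}

The papers \cite{KLOU,UW} use compactly supported sources, that is, data of the type $\D_c$. A \emph{symmetry} on an open set is a vector field $X$ with $\Lie_X\hat g=0$, $X\hat\phi=0$ and $\Lie_X\hat F=0$. Put $V^+=V\cap\{s>s_+\}$ and consider two conditions.
\begin{itemize}
\item[(S)] No non-zero symmetry on $V^+$ is future pointing and causal at all points where it does not vanish.
\item[(L)] Microlocal linearization stability, in the sense of \cite[Definitions 4.2, 8.1, 9.2]{UW}, holds in $V^+$ with sources of sufficiently high regularity.
\end{itemize}

\begin{theorem}\label{mainc}
Theorem \ref{main} holds with $\D_c$ in place of $\D$ if each of the two backgrounds satisfies (S) or (L).
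\end{theorem}

Apart from the regularity class and the way smallness is measured, case (L) contains the Einstein-scalar and Einstein-Maxwell theorems of \cite{UW}, with no assumption on conjugate points or on the topology. Condition (S) holds as soon as one scalar invariant of the background has a time-like gradient at one point of $V^+$, since symmetries are orthogonal to that gradient. Examples are the non-flat Kasner metrics and the Schwarzschild interior. The non-degeneracy condition of \cite{KLOU} excludes all symmetries, so it also implies (S).

We do not decide whether $\D_c$ determines the metric when both (S) and (L) fail; Remark \ref{mink} shows the obstacle. The abstract theorem of \cite{UW} admits stress-energy tensors that do not come from an action. For those the unconditional statement is false, see Remark \ref{abstract}.

The proof has three parts.

\emph{(1) Construction and linearization of experiments: Sections \ref{sec-red} and \ref{sec-lin}.} We restore the conservation law by an auxiliary stress, which travels so slowly that it stays in the laboratory. We then transfer the Taylor expansion of a family of experiments to the second space-time.

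\emph{(2) Interaction of three beams: Sections \ref{sec-int} and \ref{sec-inv}.} We extract from the data a gauge invariant interaction symbol and show that it is never zero. Its presence gives the conformal class, and its norm gives the conformal factor.

\emph{(3) Switching off the source: Section \ref{sec-off}.} We cancel the charges left in the laboratory by emitting further waves after the measurement.

\section{The reduced equations and the conservation law}\label{sec-red}
We write $u=\hat u+w$, with $w=(h,\varphi,a)$, to mean $g=\hat g+h$, $\phi=\hat\phi+\varphi$ and $F=\hat F+da$. Sources are paired with perturbations by integration, written $\langle\F,w\rangle$. Infinitesimal diffeomorphisms and gauge transformations act by
\[
K_u(X,\lambda)=(\Lie_Xg,\ X\phi,\ \iota_XF+d\lambda).
\]
The invariance of \eqref{action} gives $K_u^*E(u)=0$. For $\F=(\mathscr T,\F^\phi,J)$, the conservation law $K_u^*\F=0$ reads
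\begin{equation}\label{cons}
-2\nabla_b\mathscr T^{bc}+\F^\phi\nabla^c\phi+F^c{}_bJ^b=0,\qquad \p_bJ^b=0.
\end{equation}
The second equation does not involve $u$, because $J$ is a density. Let $K=K_{\hat u}$, and let $\bL$ be the linearization of $E$ at $\hat u$. Then $\bL^*=\bL$ and $K^*\bL=0$.

We use the wave and Lorenz gauge $H(w)=0$, where
\[
H(w)=\big(g_{bc}g^{de}(\Gamma^c_{de}-\hat\Gamma^c_{de}),\ g^{bc}\hat\nabla_ba_c\big).
\]
Its linearization is $Dw=(\hat\nabla^b\bar h_{bc},\hat\nabla^ba_b)$, with $\bar h=h-\frac12(\tr h)\hat g$. Adding the usual first derivatives of $H$ to $E(\hat u+w)$ gives the reduced operator $\bR(w)$. Its principal part is $g^{bc}\p_b\p_cw$, up to an invertible algebraic factor. Its linearization is
\begin{equation}\label{P}
\bP=\bL-D^*\mathsf cD=G\Box+\text{lower order terms},\qquad \mathsf c=\operatorname{diag}(\tfrac12,1).
\end{equation}
Here perturbations are turned into sources by $dv_{\hat g}$ and the non-degenerate form
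\[
G(w,w)=\tfrac14\big(h_{bc}h^{bc}-\tfrac12(\tr h)^2\big)+|\varphi|^2+a_ba^b .
\]
Note that $\bP^*=\bP$, and that $DK$ has principal part $\Box$.

We use three standard facts; see \cite[Chapter VI and Appendix III]{Cb}, \cite{HKM} and \cite[Appendices A and B]{KLU1}.
\begin{itemize}
\item[(i)] If $\bR(w)=\F$, $K_u^*\F=0$ and $w=0$ in the past, then $H(w)$ solves a homogeneous wave system. Hence $H(w)=0$ and $E(u)=\F$.
\item[(ii)] A small experiment can be brought to the gauge $H=0$ by a wave map close to the identity and a choice of $a$. (A potential $a$ exists because the closed form $F-\hat F$ vanishes in the past.) This costs a fixed number of derivatives and a thin layer at the top of $M(t_0)$. It changes neither the record nor the fields outside the future of the perturbation.
\item[(iii)] Consider a system in which each unknown satisfies a wave equation for a metric depending on the unknowns, with coupling through at most first derivatives, and with the zero solution for zero source. For small compactly supported sources it has a unique solution on $M(t_0)$ vanishing in the past. The solution obeys energy estimates and finite speed of propagation, and depends smoothly on smooth sources.
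\end{itemize}
In (iii) the metrics may differ from one unknown to another, since each component has its own energy estimate. We only use metrics whose unperturbed causal cones lie in those of $\hat g$.

For a small $\beta>0$ put
\[
U=\{s_--\beta<s<s_++\beta,\ |y|<r/2\},\qquad \overline U\subset V\cap I^+(\mu(-1)).
\]
A source $f$ is \emph{admissible} if it is smooth, compactly supported in $U$, and its current is divergence free. Its other components are arbitrary.

Choose a unit time-like vector field $\nu$ on $M$, parallel to $\p_s$ near $\overline V$, and put
\[
\kappa=\hat g+C(\hat g+\nu^\flat\otimes\nu^\flat).
\]
This is a Lorentzian metric whose causal vectors are time-like for $\hat g$. We take the constant $C$ so large that, near $\overline V$, they satisfy $|dy|\le\frac r{16}|ds|$. For a one-form $Y$, let $S(Y)$ be the source with no scalar part, no current, and stress
\[
(\kappa^{bd}\kappa^{ce}+\kappa^{be}\kappa^{cd}-\kappa^{bc}\kappa^{de})\,\hat\nabla_dY_e\ dv_{\hat g}.
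\]
A tensor of this form serves as a gauge fixing term in \cite{KR}. Here it is part of the physical source.

\begin{prop}\label{exist}
For every sufficiently small admissible $f$, the system
\begin{equation}\label{system}
\bR(w)=f+S(Y),\qquad K_u^*\big(f+S(Y)\big)=0
\end{equation}
has a smooth solution $(w,Y)$ vanishing in the past. It depends smoothly on $f$ and is zero for $f=0$. The field $u=\hat u+w$ is an experiment with $H(w)=0$ and source $f+S(Y)$. Within $V$, this source is supported in $\{|y|\le 3r/4\}$.
\end{prop}

\begin{proof}
The second equation of \eqref{cons} holds by admissibility. When we apply $\nabla_b$ to the stress of $S(Y)$, the second derivatives coming from its last two terms cancel. The remaining principal part is $\kappa^{ce}\kappa^{bd}\p_b\p_dY_e$. All other terms in the first equation of \eqref{cons} contain at most first derivatives of $w$, $Y$ and $f$. So \eqref{system} is a system as in (iii), with the metric $g$ for $w$ and the metric $\kappa$ for $Y$. Its solution vanishes outside $J^+(\supp f)$. By (i), $H(w)=0$ and $E(u)=f+S(Y)$.

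Once $w$ is known, the equation for $Y$ is linear and its right hand side is supported in $\supp f$. Hence $\supp Y\subset J_\kappa^+(\supp f)$. A $\kappa$-causal curve from $U$ stays in $\{|y|\le3r/4\}$ until it has left the laboratory through the top disc. That disc is acausal, so the curve never meets $I_g^-(\Phi_g(Z))$ afterwards. This proves \eqref{confined}.
\end{proof}

\section{Linearization of the data}\label{sec-lin}
From now on, objects on one space-time are unprimed and objects on the other are primed. The roles can be exchanged.

Assume \eqref{hyp} for $\D$ or for $\D_c$. The experiment on $M'$ that has the same record as $\hat u$ has no source in the past of its laboratory. By (ii) and uniqueness, it is isometric to $\hat u'$ there. So the backgrounds agree in Fermi coordinates, and we identify $V$ with $V'$. Next, for small $\varphi\in C_c^\infty(U)$ the field $(\hat g,\hat\phi+\varphi,\hat F)$ is a compactly supported experiment. Comparing the recorded sources gives $\V(\hat\phi+\varphi)=\V'(\hat\phi+\varphi)$. Hence $\bL=\bL'$ and $\bP=\bP'$ in $U$.

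Put $\sigma_0=s_++3\beta<1$. Beyond these identifications, Sections \ref{sec-lin}--\ref{sec-inv} use only the following consequence of \eqref{hyp}.
\begin{itemize}
\item[(M)] On either space-time, every sufficiently small experiment from Proposition \ref{exist} has the same record on $\{s<\sigma_0\}$ as some element of $\E(\delta)$ on the other.
\end{itemize}

Let $f_1,f_2,f_3$ be admissible. Let $u_\eps=\hat u+w_\eps$ be the experiment given by $f=\sum\eps_jf_j$, and let $\F_\eps$ be its source. For non-empty $I\subset\{1,2,3\}$ put $\eps_I=\prod_{j\in I}\eps_j$. We denote by $w_I$, $Y_I$, $\F_I$ the Taylor coefficients of $\eps_I$. Condition (M) does not say that the matching experiments depend smoothly on $\eps$. The next lemma supplies what we need. Put
\[
\sigma=s_++2\beta,\qquad V_0=V\cap\{s<\sigma,\ |y|<7r/8\},\qquad \Omega'=I^-(V_0)\subset M'.
\]

\begin{lemma}\label{expand}
There are smooth coefficients $w'_I$ on $\Omega'$, supported in $J^+(\mu(-1))$, and $\Theta_I$ on $V_0$, such that $w'=\sum\eps_Iw_I'$, $u'=\hat u'+w'$ and $\Theta=\id+\sum\eps_I\Theta_I$ satisfy
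\begin{equation}\label{formal}
\bR'(w')=E'(u')=\F'\ \text{ in }\Omega',\qquad \Theta^*u'=u_\eps\ \text{ in }V_0,
\end{equation}
modulo $\eps_1^2,\eps_2^2,\eps_3^2$. Here $\F'=\Theta_*\F_\eps$ in $V_0$ and $\F'=0$ elsewhere. All coefficients with index $I$, primed or not, are multilinear in $(f_j)_{j\in I}$ and continuous in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Let $u'_\eps=\hat u'+w'_\eps$ be the experiment given by (M), brought to the gauge $H=0$. Put $\Theta_\eps=\Phi_{g'_\eps}\circ\Phi_{g_\eps}^{-1}$. By (M) and \eqref{confined}, these satisfy \eqref{formal} exactly, even with a slightly larger $\sigma$. Both $w'_\eps$ and $\Theta_\eps-\id$ are uniformly small in $C^{k-k_1}$, where $k_1$ depends only on $n$. The map $\Theta_\eps$ is the identity near $\mu(-1)$. Being an isometry, it satisfies
\begin{equation}\label{ode}
\p_b\p_c\Theta^d=\Gamma^e_{bc}\,\p_e\Theta^d-(\Gamma'^{\,d}_{ee'}\circ\Theta)\,\p_b\Theta^e\,\p_c\Theta^{e'} ,
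\end{equation}
with the Christoffel symbols of $g_\eps$ and $g'_\eps$. Along any curve in $V_0$ starting from $\mu(-1)$, this is an ordinary differential equation for $(\Theta,\p\Theta)$.

Say that a family has an expansion of order $p$ if it is a polynomial in $\eps$ up to $O(|\eps|^{p+1})$. Since $\F_\eps=O(|\eps|)$ and $\Theta_\eps$ is bounded, $\F'_\eps=O(|\eps|)$. The energy estimate for $\bR'(w'_\eps)=\F'_\eps$ gives $w'_\eps=O(|\eps|)$, and \eqref{ode} then gives $\Theta_\eps=\id+O(|\eps|)$. These are expansions of order $0$.

Suppose that $w'_\eps$ and $\Theta_\eps$ have expansions of order $p-1\geq 0$. As $\F_\eps$ is smooth and vanishes at $\eps=0$, the source $\F'_\eps$ has an expansion of order $p$. So does $\bR'(w'_\eps)-\bP'w'_\eps$, which is at least quadratic in $w'_\eps$. The linear energy estimate for $\bP'$ gives an expansion of order $p$ for $w'_\eps$, and \eqref{ode} gives one for $\Theta_\eps$. We stop at $p=3$. Each step loses a bounded number of derivatives and decreases $\sigma$ slightly. This fixes $k_0(n)$ and the smallness of $\delta$.

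The coefficients are determined recursively by linear wave equations with zero data in the past, and by linear ordinary differential equations along curves from $\mu(-1)$. The right hand sides are multilinear in the coefficients already found. This gives smoothness, multilinearity and continuity.
\end{proof}

By multilinearity, the identities of Lemma \ref{expand} extend to complex valued admissible sources.

\section{Nonlinear interactions of Gaussian beams}\label{sec-int}
Let $\tau\to\infty$ be a parameter. A family is \emph{negligible} if it is $O(\tau^{-\infty})$ in $C^\infty$ on compact sets. We write $\equiv$ for equality modulo negligible families. All families below grow at most polynomially in $\tau$, in each seminorm. By Lemma \ref{expand} this is inherited by all the Taylor coefficients. So a product with one negligible factor is negligible.

\subsection{Construction of beams and their sources}
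For a covector $\xi\ne0$, the operators $D$ and $K$ have the symbols
\[
D(\xi)w=(\xi^b\bar h_{bc},\ \xi^ba_b),\qquad K(\xi)(X,\lambda)=(\xi\otimes X^\flat+X^\flat\otimes\xi,\ 0,\ \lambda\xi).
\]
The first is surjective, the second is injective, and $D(\xi)K(\xi)=\xi\cdot\xi$. Put
\[
\X_\xi=\ker D(\xi),\qquad \G_\xi=\operatorname{ran}K(\xi).
\]
If $\xi$ is null, then $\G_\xi\subset\X_\xi$. Complete $\xi$ to a null frame with orthonormal space-like vectors $e_i$. On $\X_\xi$ one finds
\[
G(w,w)=\tfrac14\sum h(e_i,e_j)^2+|\varphi|^2+\sum|a(e_i)|^2.
\]
So $G$ is non-negative on $\X_\xi$, and its null space there is $\G_\xi$.

We recall the Gaussian beam construction \cite{Ra,FO}. Let $\gamma$ be a compact piece of the null geodesic through $(x,\xi)$, and extend $\xi$ by parallel transport. Near $\gamma$ there is a complex phase $\theta$ with
\[
\theta=0\ \text{ and }\ d\theta=\xi\ \text{ on }\gamma,\qquad \operatorname{Im}\theta\ge c\operatorname{dist}(\cdot,\gamma)^2,\quad c>0,
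\]
such that $d\theta\cdot d\theta$ vanishes to infinite order on $\gamma$. Conjugate points are no obstruction. A \emph{beam} is a section $e^{i\tau\theta}A$, with $A\sim\sum_{p\ge0}\tau^{-p}A^{(p)}$ supported in a thin tube around $\gamma$. It solves a wave system modulo negligible terms if and only if the Taylor series of the $A^{(p)}$ along $\gamma$ solve the transport equations. Their initial values on a hypersurface transversal to $\gamma$ at $x$ are free and determine them. The Taylor series of $\theta$ along $\gamma$ is likewise determined by its values near $x$.

Write $\bP=G(\Box+2B^b\hat\nabla_b+\cdots)$. On $\gamma$, the first transport equation gives $A^{(0)}=\rho\,\Pi\alpha$, where $\alpha=A^{(0)}(x)$,
\begin{equation}\label{rho}
\operatorname{div}(\rho^2\nabla\theta)=0\ \text{ on }\gamma,\qquad\rho(x)=1,
\end{equation}
and $\Pi$ is parallel transport from $x$ for the real connection $\hat\nabla+B$. Since $\bP^*=\bP$, each $B^b$ is skew for $G$. Therefore $\Pi$ preserves $G$.

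\begin{lemma}\label{beam}
The map $\Pi$ is a $G$-isometry of $\X_{\xi(x)}$ onto $\X_{\xi(q)}$ for every $q\in\gamma$. Let $\alpha\in\X_{\xi(x)}$, let $O$ be a small coordinate ball around $x$, and let $\chi$ pass monotonically from $0$ to $1$ along $\gamma$ inside $O$, in either time direction. Then there are a beam $v$, with leading amplitude $\chi\rho\,\Pi\alpha$ on $\gamma$, and a source $f\in C_c^\infty(O)$ with divergence free current, such that
\[
\bP v\equiv\bL v\equiv f,\qquad K^*f\equiv0.
\]
Outside $O$, the beam vanishes where $\chi$ does. The source $f$ depends only on the operators in $O$.
\end{lemma}

\begin{proof}
We construct a beam $\tilde v=e^{i\tau\theta}A$ with $\bP\tilde v\equiv0$. We choose its initial values successively so that, on the initial hypersurface,
\[
D(d\theta)A^{(0)}=0,\qquad A^{(0)}(x)=\alpha,\qquad iD(d\theta)A^{(p)}=-DA^{(p-1)} .
\]
This is possible because $D(d\theta)$ is surjective. By \eqref{P}, $(DK)^*\mathsf cD\tilde v=-K^*\bP\tilde v\equiv0$. So the amplitudes of $D\tilde v$ solve transport equations with zero initial values, and $D\tilde v\equiv0$. In particular $\Pi\alpha\in\X_\xi$ along $\gamma$. As $\Pi$ is invertible and preserves $G$, the first claim follows.

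Extend $\chi$ to the tube, with $d\chi=0$ outside $O$. Then $D(\chi\tilde v)\equiv D(d\chi)\tilde v$. Surjectivity of $D(d\theta)$ gives a beam $z$ supported in $O$, with amplitude $O(\tau^{-1})$, such that $Dz\equiv D(d\chi)\tilde v$. Put $v=\chi\tilde v-z$. Then $Dv\equiv0$, so
\begin{equation}\label{source}
\bL v\equiv\bP v\equiv[\bP,\chi]\tilde v-\bP z\equiv e^{i\tau\theta}\big(2i\tau\,(d\theta\cdot d\chi)\,GA^{(0)}+O(1)\big).
\end{equation}
The source $[\bP,\chi]\tilde v-\bP z$ is supported in $O$, and $K^*$ of it is negligible because $K^*\bL=0$. In particular the divergence of its current is negligible, and it has integral zero. By the Poincar\'e lemma with compact supports, it is the divergence of a negligible current supported in $O$. Subtracting that current gives $f$.
\end{proof}

\subsection{The interaction symbol}
Fix $q\in M$, and let $E_0$ be the operator $E$ with $\V=0$ on the vector space $T_qM$. We expand it around the constant metric $\hat g(q)$ with zero matter fields. Each term in the Taylor expansion of $E(\hat u+w)$ carries at most two derivatives of $w$ in total. At $q$, the terms with exactly two derivatives are those of $E_0$.

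Let $\xi_0,\dots,\xi_3\in T_q^*M$ be pairwise non-parallel null covectors with sum zero. Put $\xi_I=\sum_{j\in I}\xi_j$. For $|I|=2$ this covector is not null. Given $A_j\in\X_{\xi_j}$, consider perturbations
\begin{equation}\label{plane}
w=\sum_I\eps_IA_I\,e^{i\xi_I(x)}\quad\text{such that}\quad E_0=\eps_1\eps_2\eps_3\,\mathscr N\,e^{-i\xi_0(x)}
\end{equation}
modulo $\eps_1^2,\eps_2^2,\eps_3^2$, with constant $A_I$ and $\mathscr N$. We define $\M_q(A_0,A_1,A_2,A_3)$ to be the pointwise pairing of $\mathscr N$ with $A_0$. It is a density at $q$.

\begin{prop}\label{symbol}
The form $\M_q$ is well defined and multilinear. Its norm
\[
\|\M_q\|=\sup\big\{|\M_q(A_0,\dots,A_3)|:\ A_j\in\X_{\xi_j}\text{ real},\ G(A_j,A_j)\le1\big\}
\]
is finite and not zero. If $\hat g(q)$ is multiplied by $e^{2\omega}$ and the $\xi_j$ are kept fixed, the norm is multiplied by $e^{(n-2)\omega}$.
\end{prop}

\begin{proof}
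\textbf{Step 1:} We show that $\M_q$ is well defined and gauge invariant. Let $\bL(\xi)$ be the principal symbol of $\bL$. If $\xi$ is not null, $D(\xi)K(\xi)$ is invertible, and \eqref{P} gives $\ker\bL(\xi)=\G_\xi$. By symmetry, the range of $\bL(\xi)$ is the annihilator of $\G_\xi$. If $\xi$ is null, \eqref{P} gives $\X_\xi\subset\ker\bL(\xi)$.

Thus the first order terms of $E_0$ vanish. By the identity $K_u^*E_0=0$, the quadratic term in the equation for $A_{jl}$ annihilates $\G_{\xi_j+\xi_l}$. So $A_{jl}$ exists, is unique modulo that space, and can be chosen bilinear in $(A_j,A_l)$. The choice of $A_{123}$ does not affect $\M_q$, since $\bL(\xi_0)A_0=0$.

The formal gauge transformation generated by $\eps_Ie^{i\xi_I(x)}(X,\lambda)$ preserves the form \eqref{plane}. It adds an arbitrary element of $\G_{\xi_I}$ to $A_I$, and otherwise changes only the $A_J$ with $J\supset I$. It does not change $\mathscr N$, because $E_0$ is covariant and has only a top order term. Hence $\M_q$ is independent of the choice of the $A_{jl}$, and vanishes if $A_j\in\G_{\xi_j}$ for some $j\geq1$. The identity $K_u^*E_0=0$ shows that it also vanishes for $A_0\in\G_{\xi_0}$. So $\M_q$ descends to the Euclidean spaces $\X_{\xi_j}/\G_{\xi_j}$, and its norm is finite.

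\textbf{Step 2:} We show that $\M_q\neq0$. The $\xi_j$ span a three-dimensional Lorentzian subspace. Accordingly, write $\hat g(q)=\eta+dz^2+|dz'|^2$, with $\eta$ the Minkowski metric on $\R^{1+2}$, $z\in\R$ and $z'\in\R^{n-4}$. Take zero matter fields and
\[
g=e^{-2\psi}\tilde g+e^{2\psi}dz^2+|dz'|^2,
\]
where $\tilde g$ and $\psi$ live on $\R^{1+2}$. Then
\[
\Scal(g)\,dv_g=\big(\Scal(\tilde g)+2\Box_{\tilde g}\psi-2|d\psi|_{\tilde g}^2\big)\,dv_{\tilde g}\,dz\,dz' .
\]
The components of $\Ric(g)$ are linear combinations of $\Ric(\tilde g)-2\,d\psi\otimes d\psi$ and $\Box_{\tilde g}\psi$. This is the polarized $U(1)$ reduction, see \cite{Cb,LV}. By the displayed formula, the pairing of $E_0$ with $\p g/\p\psi$ is $2\,\Box_{\tilde g}\psi\,dv_{\tilde g}\,dz\,dz'$.

We choose
\[
\psi=\sum_{j=1}^3\eps_je^{i\xi_j(x)},\qquad \tilde g=\eta+\sum_{j<l}\eps_j\eps_l\,h_{jl}\,e^{i(\xi_j+\xi_l)(x)},\qquad h_{jl}=-2\,\frac{\xi_j\otimes\xi_l+\xi_l\otimes\xi_j}{\xi_j\cdot\xi_l}.
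\]
The first order amplitudes of $g$ all equal $A=2(dz^2-\eta)$, which is also $\p g/\p\psi$ at $\eps=0$. Since $\bar A=4dz^2+2|dz'|^2$, we have $A\in\X_{\xi_j}$ for $j=0,\dots,3$. The trace reverse of $h_{jl}$ is annihilated by $\xi_j+\xi_l$. So, modulo the $\eps_j^2$, the coordinates are harmonic for $\tilde g$, and
\begin{gather*}
\Ric(\tilde g)=-\tfrac12\Box_\eta\tilde g=2\,d\psi\otimes d\psi,\\
\Box_{\tilde g}\psi=\eps_1\eps_2\eps_3\big(h_{23}(\xi_1,\xi_1)+h_{13}(\xi_2,\xi_2)+h_{12}(\xi_3,\xi_3)\big)e^{-i\xi_0(x)} .
\end{gather*}
Thus $g$ is of the form \eqref{plane}. With $c_1=\xi_2\cdot\xi_3$, $c_2=\xi_1\cdot\xi_3$ and $c_3=\xi_1\cdot\xi_2$, all real and non-zero, we obtain
\begin{equation}\label{amplitude}
\M_q(A,A,A,A)=-8\,\frac{c_1^2c_2^2+c_2^2c_3^2+c_3^2c_1^2}{c_1c_2c_3}\,dv_{\hat g}\neq0 .
\end{equation}

\textbf{Step 3:} For constant $\omega$, the map $(g,\phi,a)\mapsto(e^{2\omega}g,\phi,e^\omega a)$ multiplies the Lagrangian with $\V=0$ by $e^{(n-2)\omega}$. It maps the spaces $(\X_{\xi_j},G)$ of the metric $\hat g(q)$ isometrically onto those of $e^{2\omega}\hat g(q)$. This gives the last claim.
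\end{proof}

The polarizations $\xi\otimes\xi$ used in \cite[Section 5]{UW} lie in $\G_\xi$, where $\M_q$ vanishes. This is why we need a different computation.

\subsection{The observed interaction}
Take points $x_0,\dots,x_3\in U$, null covectors $\xi_j$ at $x_j$, and real $\alpha_j\in\X_{\xi_j}$. Let $\gamma_j\subset M$ and $\gamma_j'\subset M'$ be the maximal null geodesics through $(x_j,\xi_j)$. In either space-time, the \emph{four rays} are the part of $\gamma_0$ up to $x_0$ and the parts of $\gamma_1,\gamma_2,\gamma_3$ from $x_1,x_2,x_3$ onwards. The configuration is \emph{generic} if
\[
x_j\notin\gamma_l\cup\gamma'_l\quad\text{for all }j\ne l.
\]
Assume this, and choose small disjoint balls $O_j\subset U$ around $x_j$ whose closures miss $\gamma_l\cup\gamma_l'$ for $l\neq j$. Lemma \ref{beam} gives sources $f_j\in C_c^\infty(O_j)$, the same for both space-times, and beams $v_j$, $v_j'$. We let $v_0,v'_0$ travel to the past and the others to the future. Apply Section \ref{sec-lin} to $f_1,f_2,f_3$ and put
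\[
\I=\langle f_0,w_{123}\rangle,\qquad \I'=\langle f_0,w'_{123}\rangle .
\]

\begin{prop}\label{inter}
For a generic configuration, $\I\equiv\I'$. If the four rays in $M$ have no common point, then $\I\equiv0$. If they have exactly one common point $q$, and $\sum\xi_j(q)=0$, then
\begin{equation}\label{asym}
\I=\tau^{2-n/2}\Big(C_q\,\M_q(\Pi\alpha_0,\dots,\Pi\alpha_3)\prod_{j=0}^3\rho_j(q)+O(\tau^{-1})\Big).
\end{equation}
In coordinates at $q$, the constant $C_q\ne0$ depends only on the Hessian of $\sum\theta_j$. The same statements hold for $\I'$ in $M'$.
\end{prop}

\begin{proof}
\textbf{Step 1:} Let $\Gamma_I$ be the union of the parts of $\gamma_j$ and $\gamma_j'$, $j\in I$, that lie in or after $\overline O_j$. We show by induction on $|I|$ that, in both space-times,
\begin{equation}\label{low}
\F_j\equiv f_j,\qquad \F_I\equiv0\ \ (|I|\ge2),\qquad w_j\equiv v_j,\qquad w_{jl}\equiv e^{i\tau(\theta_j+\theta_l)}B_{jl},
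\end{equation}
where $B_{jl}\sim\sum_{p\geq0}\tau^{-p}B_{jl}^{(p)}$ is supported near the intersection points of the two rays. We also show that $\Theta_I$ is negligible in $V_0\setminus\Gamma_I$ for $|I|\le2$.

First consider the sources. By \eqref{system}, $Y_I$ solves a linear wave equation for $\kappa$. For $I=\{j\}$ its right hand side comes from $K^*f_j\equiv0$. For $|I|\geq 2$, each term on the right contains either some $Y_J$ with $J\subsetneq I$, or some $f_j$ together with a $w_J$, $j\notin J$. The latter is negligible on $O_j$. So $Y_I\equiv0$, which gives the claim for $\F_I$. Each term of $\F'_I-\F_I$ contains some $\F_J$ and some $\Theta_{J'}$, with $J\cap J'=\emptyset$. If $|J|\ge2$, then $\F_J\equiv0$. If $J=\{j\}$, then $\Theta_{J'}$ is negligible on $O_j$. So $\F_I'\equiv\F_I$.

Next consider the waves. The equation $\bP w_j=\F_j$ and the energy estimate give $w_j\equiv v_j$. The reduced equation then shows that $\bP w_{jl}$ is $\tau^2e^{i\tau(\theta_j+\theta_l)}$ times an amplitude of order zero, modulo negligible terms. This is negligible away from the finitely many points where the two rays meet. At these points the directions are distinct, so $\xi_j+\xi_l$ is not null and the symbol of $\bP$ is invertible. The terms of $B_{jl}$ can therefore be found algebraically, one after the other, with a negligible error. The energy estimate gives the last relation in \eqref{low}. The same argument applies in the past set $\Omega'$.

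Finally, the $\eps_I$ coefficient of \eqref{ode} is a linear differential equation for $(\Theta_I,\p\Theta_I)$ along curves, with zero data at $\mu(-1)$. For $|I|\leq 2$ its right hand side is negligible off $\Gamma_I$. Since $\Gamma_I$ is a finite union of curves and $n\ge4$, each point of $V_0\setminus\Gamma_I$ can be reached from $\mu(-1)$ within this set. So $\Theta_I$ is negligible there.

\textbf{Step 2:} Near $\overline O_0$, all of $w_I,w'_I,\Theta_I$ with $|I|\le2$ are negligible. With $X=\Theta_{123}$, the top coefficient of $\Theta^*u'=u_\eps$ becomes
\[
h_{123}-h'_{123}\equiv\Lie_X\hat g,\qquad \varphi_{123}-\varphi'_{123}\equiv X\hat\phi,\qquad d(a_{123}-a'_{123})\equiv d\iota_X\hat F .
\]
By the Poincar\'e lemma, $w_{123}-w'_{123}\equiv K(X,\lambda)$ on $O_0$, with $\lambda$ of polynomial growth in $\tau$. Since $K^*f_0\equiv0$, we get $\I\equiv\I'$.

\textbf{Step 3:} Let $\mathbf N$ be the $\eps_1\eps_2\eps_3$ coefficient of $E(\hat u+\sum_{|I|\le2}\eps_Iw_I)$. The unreduced equation gives $\bL w_{123}+\mathbf N=\F_{123}\equiv0$. The supports of $v_0$ and $w_{123}$ meet in a compact set, so
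\[
\I\equiv\langle\bL v_0,w_{123}\rangle=\langle\bL w_{123},v_0\rangle\equiv-\langle\mathbf N,v_0\rangle .
\]
The same holds in $M'$, where this compact set lies in $\Omega'$. By \eqref{low}, the right hand side is $-\tau^2\int e^{i\tau\Sigma}b$ modulo negligible terms. Here $\Sigma=\sum_{j=0}^3\theta_j$, and $b$ is a density valued amplitude of order zero. On the support of $b$, we have $\operatorname{Im}\Sigma>0$ except at common points of the four rays. If there are none, $\I\equiv0$.

Suppose that $q$ is the only one and that $d\Sigma(q)=\sum\xi_j(q)=0$. The Hessian of $\operatorname{Im}\Sigma$ at $q$ is positive definite, because the rays have distinct directions. The point $q$ lies outside all $O_j$, so the cutoffs equal $1$ there. Evaluate the $\eps_j\eps_l$ coefficient of $E(u_\eps)=\F_\eps$ at $q$, and take the coefficient of $\tau^2$. This shows that $A_j=\rho_j(q)\Pi\alpha_j$ and $A_{jl}=B_{jl}^{(0)}(q)$ satisfy the condition in \eqref{plane}. Hence the leading term of $b$ at $q$ is $\M_q(A_0,\dots,A_3)$. Stationary phase \cite[Theorem 7.7.5]{Ho} gives \eqref{asym}.
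\end{proof}

\section{The inverse problem}\label{sec-inv}
Consider four future pointing null vectors at points $x_0,\dots,x_3\in U$. We call them a \emph{regular crossing} at $q\in M$ if
\begin{itemize}
\item their geodesics are distinct;
\item each of the four rays reaches $q$ strictly before the first cut point of $x_j$ along it;
\item the four directions at $q$ span a three-dimensional space.
\end{itemize}
We use the following theorem of Feizmohammadi, Lassas and Oksanen.

\begin{theorem}[{\cite[Theorem 1.3]{FLO}}]\label{flo}
Let two globally hyperbolic space-times $M$, $M'$ contain isometric copies of the tube $U$ around $\mu([s_-,s_+])$. Let $\mathscr R$ be a set of quadruples of future pointing null vectors over $U$. Suppose that, in each of the two space-times, the four rays of every element of $\mathscr R$ have a common point, and every regular crossing belongs to $\mathscr R$. Then there is a conformal diffeomorphism $\Psi:I(p_-,p_+)\to I(p'_-,p'_+)$ which is the identity near $\mu((s_-,s_+))$.
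\end{theorem}

This is the cited theorem with the source curve $\mu|_{[s_-,s_++\beta/2]}$, the receiver curve $\mu|_{[s_--\beta/2,s_+]}$, and thin source and receiver regions inside $U$. These regions are allowed to overlap.

\begin{lemma}\label{generic}
The four rays of a regular crossing at $q\in M$ have no other common point. Every regular crossing at $q$ is a limit of generic regular crossings at $q$.
\end{lemma}

\begin{proof}
Suppose that there is a common point before $q$. Follow $\gamma_1$ from $x_1$ to that point, then $\gamma_2$ to $q$, then $\gamma_1$ again. This causal curve has a corner. So the points of $\gamma_1$ just after $q$ lie in $I^+(x_1)$, contrary to regularity. A common point after $q$ is excluded in the same way, using $\gamma_0$.

The null cut function is lower semicontinuous \cite[Chapter 9]{BEE}. Hence regularity persists if we slide the $x_j$ slightly along their geodesics, or turn the directions at $q$ slightly within their span. Different directions give different geodesic segments near $x_j$, and a given geodesic of $M'$ contains at most countably many of them. Turning the directions one after the other, we can therefore make $\gamma_0',\dots,\gamma_3'$ distinct. Distinct null geodesics meet in a discrete set, so sliding the $x_j$ then makes the configuration generic.
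\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1:} We determine the conformal class. Take a generic regular crossing at $q\in M$. Any three distinct null directions are linearly independent. So we can choose non-zero covectors $\xi_j$ along the four geodesics with $\sum\xi_j(q)=0$. By Lemma \ref{beam} and Proposition \ref{symbol}, there are $\alpha_j$ for which the leading term of \eqref{asym} is not zero. Then $\I'$ is not negligible. By Proposition \ref{inter}, the four rays in $M'$ have a common point.

The same follows for every regular crossing in $M$, by Lemma \ref{generic}. Indeed, the common points of the approximating rays lie in the compact set $J^+(\overline U)\cap J^-(\overline U)\subset M'$. A ray leaves this set and does not return, so their affine parameters stay bounded, and a subsequence converges to a common point of the limiting rays.

The argument applies equally with $M$ and $M'$ exchanged. Let $\mathscr R$ be the set of quadruples that are regular crossings in at least one of the two space-times. It satisfies the hypotheses of Theorem \ref{flo}. We obtain $\Psi$, with $\Psi^*\hat g'=e^{2\omega}\hat g$ and $\omega=0$ near $\mu((s_-,s_+))$.

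\textbf{Step 2:} Let $q\in I(p_-,p_+)$ be a point not on $\mu$. We construct a regular crossing at $q$. The last point of $\mu$ in $J^-(q)$ and the first point of $\mu$ in $J^+(q)$ lie in $\mu((s_-,s_+))$. They are joined to $q$ by achronal null geodesics. Move both points slightly towards $q$ along these geodesics. Then $q$ is strictly before their cut points, since a cut point is either conjugate or joined by a second null geodesic \cite[Chapter 9]{BEE}, and either case would contradict achronality.

If necessary, turn the outgoing direction slightly so that it differs from the incoming one. Choose a three-dimensional subspace containing both, and in it three distinct null directions close to the incoming one. This gives a regular crossing at $q$, which we make generic by Lemma \ref{generic}. Its points $x_j$ lie in the open set where $\Psi$ is the identity. Normalize the covectors so that $\sum\xi_j(q)=0$.

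\textbf{Step 3:} We show that $\omega(q)=0$. Both diamonds are causally convex, so all common points of the four rays lie in them, together with the segments leading there. The map $\Psi$ preserves null geodesics. Hence $\Psi(q)$ is the only common point of the four rays in $M'$.

Identify the diamonds by $\Psi$. The eikonal equation is conformally invariant, and $\theta_j'=\theta_j$ near $x_j$. So the two phases have the same Taylor series along the ray up to $q$. Thus \eqref{asym} applies in both space-times, with the same covectors and the same constant $C_q$. By \eqref{rho},
\[
\rho_j'(q)=e^{-(n-2)\omega(q)/2}\rho_j(q).
\]
From $\I\equiv\I'$ we conclude that, for all real $\alpha_j\in\X_{\xi_j}$,
\[
\M_q(\Pi\alpha_0,\dots,\Pi\alpha_3)=e^{-2(n-2)\omega(q)}\,\M'_q(\Pi'\alpha_0,\dots,\Pi'\alpha_3).
\]
The transports $\Pi$ and $\Pi'$ depend on the unknown matter fields, but both are surjective isometries. Take the supremum over $G(\alpha_j,\alpha_j)\le1$ and use Proposition \ref{symbol}:
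\[
\|\M_q\|=e^{-2(n-2)\omega(q)}\|\M_q'\|=e^{-(n-2)\omega(q)}\|\M_q\| .
\]
The norm is finite and not zero, so $\omega(q)=0$. Hence $\Psi$ is an isometry.
\end{proof}

\section{Compactly supported sources}\label{sec-off}
We prove Theorem \ref{mainc} by showing that the experiments of Proposition \ref{exist} can be switched off in $V^+$. We work on one space-time.

Let $\kk$ be the finite dimensional space of symmetries on $V^+$. Choose a cylinder
\[
W=\{s_1<s<s_2,\ |y|<r_1\}\Subset V^+,\qquad r_1>3r/4,
\]
so large that every symmetry on $W$ extends to $V^+$. This is possible because restriction of Killing fields is injective on connected sets, so the dimensions stabilize as $W$ exhausts $V^+$. We may enlarge $W$ below. Afterwards we take $\beta$ so small that $\sigma_0<s_1$.

Fix a large integer $m>k+n$. Let $\HH$ be the Hilbert space of triples $(\mathscr T,\F^\phi,\varpi)$ with $\mathscr T,\F^\phi\in H_0^m(W)$ and with $\varpi^{bc}\in H_0^{m+1}(W)$ antisymmetric. We regard such a triple as a source with the divergence free current $J^c=\p_b\varpi^{bc}$. Define $C_u$ by $\langle C_u\F,X\rangle=\langle\F,K_u(X,0)\rangle$, and put $C=C_{\hat u}$. For sources with divergence free current, the conservation law is $C_u\F=0$, and
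\begin{equation}\label{taub}
\langle(C_u-C)\F,X\rangle=\langle\F,\Lie_Xw\rangle .
\end{equation}

\begin{lemma}\label{range}
The range of $C:\HH\to H_0^{m-1}(W)$ is the annihilator $\kk^\perp$ of $\kk$.
\end{lemma}

\begin{proof}
The adjoint acts on $H^{1-m}(W)$ by $X\mapsto(\Lie_X\hat g,X\hat\phi,-\frac12\Lie_X\hat F)$. Its kernel is $\kk$, as distributional Killing fields are smooth. On a bounded Lipschitz domain, Ne\v cas' inequality $\|v\|_{H^l}\lesssim\|\p v\|_{H^{l-1}}+\|v\|_{H^{l-1}}$ holds for every integer $l$, see \cite{AG}. The second derivatives of $X$ are combinations of first derivatives of $\Lie_X\hat g$ and of lower order terms. Applying the inequality twice gives
\[
\|X\|_{H^{1-m}(W)}\lesssim\|\Lie_X\hat g\|_{H^{-m}(W)}+\|X\|_{H^{-m}(W)} .
\]
The last term is compact. So the adjoint has closed range, and the lemma follows.
\end{proof}

Let $\mathbf B:\kk^\perp\to\HH$ be a bounded right inverse of $C$. Call $f\in\HH$ \emph{conserved} if $Cf=0$. Its Taub charge $\Q(f)\in\kk^*$ is defined by
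\[
\Q(f)(X)=\langle f,\Lie_X\bP^{-1}f\rangle,
\]
where $\bP^{-1}$ is the retarded inverse. Fix a Euclidean norm on $\kk^*$.

\begin{lemma}\label{charges}
Assume (S) or (L). Then there is a continuous map $z\mapsto f_z$, from the closed unit ball of $\kk^*$ to the conserved sources, with $|\Q(f_z)-z|\le\frac12$.
\end{lemma}

\begin{proof}
We may assume $\kk\neq0$. A null covector $\xi$ over $V^+$, with future pointing dual vector, defines $p_\xi\in\kk^*$ by $p_\xi(X)=\xi(X)$. This functional is constant along the geodesic of $\xi$ in $V^+$.

\textbf{Case (S).} The condition says that no $X\ne0$ has $p_\xi(X)\le0$ for all $\xi$. So the $p_\xi$ generate $\kk^*$ as a convex cone, and finitely many $p_1,\dots,p_d$ already do. This property is stable under small perturbations. We may thus assume that the base points lie in $W$ and that none lies on the geodesic of another. There are continuous $t_j(z)\geq0$ on the unit ball with $\sum t_j(z)p_j=z$: add to a linear right inverse a large multiple of a relation with positive coefficients.

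Let $v_j$, $f_j$ be future travelling beams and their sources, as in Lemma \ref{beam}, with $G(\alpha_j,\alpha_j)>0$. Take the balls in $W$, away from the other geodesics. A divergence free current with compact support in a ball has the form $\p_b\varpi^{bc}$, so $\operatorname{Re}f_j\in\HH$. Subtracting $\mathbf BC\operatorname{Re}f_j$ makes it conserved, and changes it by $O(\tau^{-\infty})$ in $\HH$. By \eqref{source},
\[
\langle f_j,\Lie_X\overline{v_j}\rangle\equiv\int e^{-2\tau\operatorname{Im}\theta}\Big(2\tau^2\chi\,(d\theta\cdot d\chi)\,\overline{d\theta(X)}\,G\big(A^{(0)},\overline{A^{(0)}}\big)+O(\tau)\Big)dv_{\hat g}.
\]
On the geodesic, $d\theta\cdot d\chi\ge0$ and $d\theta(X)=p_j(X)$. The pairing $\langle f_j,\Lie_Xv_j\rangle$ is negligible by non-stationary phase. Hence
\[
\Q(\operatorname{Re}f_j)=\tau^{2-(n-1)/2}\big(b_jp_j+o(1)\big),\qquad b_j>0 .
\]
Cross terms are negligible, because $v_l$ is negligible on $\supp f_j$ for $l\ne j$. After normalization we obtain conserved sources $\tilde f_j$ with $\Q(\sum\sqrt{t_j}\,\tilde f_j)=\sum t_jp_j+o(1)$, uniformly for bounded $t$. Fix a large $\tau$ and put $f_z=\sum\sqrt{t_j(z)}\,\tilde f_j$.

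\textbf{Case (L).} We use the following content of (L), see \cite[Section 4]{UW}. Given a null covector $\xi$ at $x\in V^+$ and a ball $O$ around $x$, there is a differentiable family of experiments in the gauge $H=0$, starting at $\hat u$, with sources supported in $O$. Its linearized source $f$ can be chosen so that, along the ray of $\xi$ after $O$, the wave $\bP^{-1}f$ is a Lagrangian distribution with principal symbol outside $\G_\xi$. The source $f$ is conserved. By \eqref{taub}, the family satisfies $\langle\F_\eps,\Lie_Xw_\eps\rangle=0$ for $X\in\kk$. Dividing by $\eps^2$ gives $\Q(f)=0$.

A Killing field that vanishes on a space-like disc is zero. So there are null covectors $\xi_j$, at distinct points of one disc in $W$, such that the $p_{\xi_j}$ span $\kk^*$. Take sources as above in small, causally unrelated balls. Let $f_*$ be their sum and $v_*=\bP^{-1}f_*$. Then $\Q(f_*)=0$. Let $W_1$ be the part of $W$ above a disc slightly later than these balls. For conserved $f$ supported in $\overline W_1$ and $R>0$,
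\[
\Q(Rf_*+R^{-1}f)(X)=\langle f,\Lie_Xv_*\rangle+R^{-2}\Q(f)(X).
\]
It suffices to show that the first term maps these $f$ onto $\kk^*$, since we can then use a linear right inverse and take $R$ large.

Suppose that $X\in\kk$ annihilates its range. Lemma \ref{range}, applied on $W_1$ with the symmetries of $W_1$, shows that $C$ has closed range there. By duality and the Poincar\'e lemma, $\Lie_Xv_*=K(X',\lambda)$ locally in $W_1$, for some distributions $X',\lambda$. The symbol of $K$ is injective, so $(X',\lambda)$ is Lagrangian near the point where the $j$-th ray enters $W_1$. The symbol of $\Lie_Xv_*$ there lies in $\G_{\xi_j}$. But it is $i\xi_j(X)$ times the symbol of $v_*$, which does not. So $\xi_j(X)=0$ for all $j$, and $X=0$.
\end{proof}

\begin{prop}\label{off}
Assume (S) or (L), and let $\delta'>0$. Every sufficiently small experiment from Proposition \ref{exist} has the same record on $\{s<\sigma_0\}$ as some element of $\E_c(\delta')$.
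\end{prop}

\begin{proof}
Let $u=\hat u+w$ be the experiment and $\F$ its source. Take a cutoff $\chi(s)$ equal to $1$ for $s\le s_1$ and to $0$ for $s\geq s_2$. Put $\F_0=\chi\F$ in $V$ and $\F_0=0$ elsewhere. Let $\eta=\|\F_0\|_{H^m}^{1/3}$, which we may assume positive. For $|z|\le1$ and $\Z\in\HH$ with $\|\Z\|\le\eta$, solve
\[
\bR(\tilde w)=\tilde\F,\qquad\tilde\F=\F_0+\eta f_z+\Z,\qquad \tilde u=\hat u+\tilde w .
\]
By the energy estimates, $\tilde w=O(\eta)$ in $H^{m+1}$. Moreover, in $H^m$ it is a Lipschitz function of $\tilde\F$, and $\tilde w=\bP^{-1}\tilde\F+O(\eta^2)$. By finite speed of propagation, $\tilde w=w$ in $I_g^-(V\cap\{s<s_1\})$. So the two records agree for $s<\sigma_0$, and $C_{\tilde u}\tilde\F\in H_0^{m-1}(W)$.

Let $\pi$ be a bounded projection of $H_0^{m-1}(W)$ onto $\kk^\perp$. Consider the map
\[
\Z\mapsto-\mathbf B\pi\big(C_{\tilde u}\tilde\F-C\Z\big)=-\mathbf B\pi\big(C\F_0+(C_{\tilde u}-C)\tilde\F\big).
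\]
By \eqref{taub}, the last term is a bounded bilinear map $H^m\times H^m\to H^{m-1}$ of $(\tilde w,\tilde\F)$. So the map has size $O(\eta^2)$ and Lipschitz constant $O(\eta)$. For small $\eta$ it has a unique fixed point $\Z=O(\eta^2)$, which is continuous in $z$. At the fixed point, $\pi C_{\tilde u}\tilde\F=0$.

It remains to make the restriction $\Xi(z)\in\kk^*$ of $C_{\tilde u}\tilde\F$ to $\kk$ vanish. We have $Cf_z=0$, $C\Z\in\kk^\perp$ and $\F_0=O(\eta^3)$. Hence \eqref{taub} gives
\[
\Xi(z)=\eta^2\Q(f_z)+O(\eta^3).
\]
For small $\eta$, the map $z\mapsto z-\eta^{-2}\Xi(z)$ therefore sends the unit ball to itself. By Brouwer's theorem, $\Xi(z)=0$ for some $z$. Then $C_{\tilde u}\tilde\F=0$, and fact (i) gives $E(\tilde u)=\tilde\F$. This source has compact support in the laboratory, and $\tilde u-\hat u=O(\eta)$ in $C^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainc}]
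Proposition \ref{off} and the hypothesis \eqref{hyp} for $\D_c$ give (M). Sections \ref{sec-lin}--\ref{sec-inv} now apply without change.
\end{proof}

\begin{remark}\label{mink}
Let the background be the four-dimensional Minkowski vacuum, and let $g\in\E_c(\delta)$. On a slice $\{t=t_1\}$ after the source, $g$ induces complete vacuum data that are Euclidean outside a compact set. Their mass is zero. By the rigidity statement of the positive mass theorem \cite{SY}, $g$ is flat to the future of the slice. So no compactly supported experiment emits gravitational radiation, and both (S) and (L) fail. A method that sends out waves must here allow the laboratory to keep a source, as Theorem \ref{main} does.
\end{remark}

\begin{remark}\label{abstract}
In \cite[Theorem 2.1]{UW} the stress-energy tensor is an arbitrary smooth function $T(g,\psi)$ of the metric and of fields $\psi$. In that generality the stability hypothesis cannot be dropped. On $\R^{1+3}$ and on $\R^{1+2}\times S^1$, with the flat metric $\hat g$ and $\hat\psi=0$, take
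\[
T(g,\psi)=\big(|g-\hat g|^2+|\psi|^2\big)\,g,
\]
where $|\cdot|$ is the Euclidean norm of the components. By the Bianchi identity the factor in front of $g$ is locally constant off the source, so it vanishes outside the laboratory. In both cases the experiments are then the small perturbations supported in the laboratory, and the data coincide. If the circle is longer than the diameter of the laboratory but shorter than the proper time from $p_-$ to $p_+$, only one of the two diamonds is simply connected.
\end{remark}

\end{document}
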